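\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\newcommand{\tq}{\tilde q}
\newcommand{\tr}{\tilde r}
\newcommand{\one}{\mathbf 1}
\newcommand{\ul}{\mathrm{ul}}

\title{Sharp inhomogeneous Strichartz estimates for Schr\"odinger operators with and without the inverse-square potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to the boundary, the range of the inhomogeneous Strichartz estimate $L^{\tq'}_tL^{\tr'}_x\to L^q_tL^r_x$ for the free Schr\"odinger equation on $\R^n$, $n\ge3$, for all time exponents $2\le q,\tq<\infty$. The case $q=\tq=2$ is the time-dependent form of the uniform Sobolev inequality of Kenig-Ruiz-Sogge. Its range is strictly larger than the one found by Foschi and Vilela, and strictly smaller than that of the stationary inequality. We also obtain the sharp range of this inequality in the presence of an inverse-square potential. The key step is a bound for the total mass of those wave packets which stay near the source for a long time, which we combine with refined decoupling.
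\end{abstract}

\section{Introduction and Main results}

Let $n\ge3$ and $U(t)=e^{it\Delta}$. We study the Duhamel operator
$$
\Gamma F(t)=\int_{-\infty}^tU(t-s)F(s)\,ds
$$
on $\R\times\R^n$, and ask for which exponents the inhomogeneous Strichartz estimate
\begin{align}
\label{IS}
\norm{\Gamma F}_{L^q_tL^r_x}\le C\norm{F}_{L^{\tq'}_tL^{\tr'}_x}
\end{align}
is true. By dilation one must have
\begin{align}
\label{scaling}
\frac1q+\frac1{\tq}=\frac n2\Big(1-\frac1r-\frac1{\tr}\Big).
\end{align}
The case $q=\tq=2$ is of special interest. For $|\beta|<1/2$ define $p_\beta$ and $r_\beta$ by
$$
\frac1{p_\beta}=\frac{n+2}{2n}-\frac\beta n,\qquad \frac1{r_\beta}=\frac{n-2}{2n}-\frac\beta n.
$$
Then \eqref{IS} becomes
\begin{align}
\label{TS}
\norm{\Gamma F}_{L^2_tL^{r_\beta}_x}\le C\norm{F}_{L^2_tL^{p_\beta}_x}.
\end{align}
Applied to $F=(i\partial_t+\Delta)(e^{-izt}\chi(\ep t)\varphi(x))$ with $z\in\R$ and $\ep\to0$, it gives
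\begin{align}
\label{KRS}
\norm{\varphi}_{L^{r_\beta}}\le C\norm{(-\Delta-z)\varphi}_{L^{p_\beta}}.
\end{align}
This is the uniform Sobolev inequality of Kenig-Ruiz-Sogge \cite{KRS}, which holds for all $|\beta|<1/2$.

The main known facts about \eqref{IS}, for finite $q$ and $\tq$, are the following.
\begin{itemize}
\item[(i)] The estimate holds when $(q,r)$ and $(\tq,\tr)$ are both admissible. The endpoint, which is \eqref{TS} with $\beta=0$, is due to Keel-Tao \cite{KT}. Estimates for non-admissible pairs were found by Cazenave-Weissler \cite{CW} and Kato \cite{Kat}.
\item[(ii)] Foschi \cite{Fos} and Vilela \cite{Vil} showed that
\begin{align}
\label{acc}
\frac1q<n\Big(\frac12-\frac1r\Big),\qquad \frac1{\tq}<n\Big(\frac12-\frac1{\tr}\Big)
\end{align}
is necessary. They also found further necessary conditions, such as $|1/r-1/\tr|\le1/n$.
\item[(iii)] By the same authors, if $1/q+1/\tq<1$ then \eqref{scaling} and \eqref{acc} are sufficient provided that
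\begin{align}
\label{FV}
\frac{n-2}{r}\le\frac n{\tr},\qquad\frac{n-2}{\tr}\le\frac nr.
\end{align}
They also proved \eqref{TS} for $|\beta|<\frac{n-2}{2n-2}$. For later refinements and borderline cases see \cite{Tag,Koh,KS}.
\end{itemize}
Condition \eqref{FV} is what one obtains by interpolating the dispersive estimate with the Keel-Tao endpoint. To our knowledge, \eqref{TS} has not been proved for any $|\beta|>\frac{n-2}{2n-2}$.

The same gap appears for operators with scaling-critical potentials. Mizutani \cite{Miz1} extended uniform Sobolev inequalities to the inverse-square potential and, following Frank \cite{Fra}, used them to bound complex eigenvalues. Strichartz estimates for such operators were proved in \cite{BPST} and, including \eqref{TS} with $\beta=0$, in \cite{BM}. In \cite{Miz2,MZZ} the stationary inequality was obtained for all $|\beta|<1/2$ under suitable assumptions on the potential. The time-dependent one stayed within the Foschi-Vilela range, since nothing more was available in the free case.

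In this paper we find the condition which replaces \eqref{FV} when $q,\tq\ge2$. The threshold for \eqref{TS} turns out to be neither $\frac{n-2}{2n-2}$ nor $\frac12$, but $\frac{n-1}{2n-1}$.

\subsection{Main results}
All estimates are proved for those $F\in L^1_tL^2_x$ for which the right hand side is finite, and then extend by density. We write $L^{p,2}$ for the Lorentz space.

\begin{theorem}
\label{theorem_1}
Let $n\ge3$, $2\le q,\tq<\infty$ and $1\le r,\tr\le\infty$. If \eqref{scaling}, \eqref{acc} and
\begin{align}
\label{new}
\frac{n-1}{r}<\frac n{\tr}+\frac1{\tq},\qquad\frac{n-1}{\tr}<\frac nr+\frac1q
\end{align}
are satisfied, then \eqref{IS} holds. Conversely, \eqref{IS} implies \eqref{scaling}, \eqref{acc} and the non-strict form of \eqref{new}. In the case $q=\tq=2$ one has the stronger estimate
\begin{align}
\label{Lorentz}
\norm{\Gamma F}_{L^2_tL^{r_\beta,2}_x}\le C_{n,\beta}\norm{F}_{L^2_tL^{p_\beta,2}_x},\qquad|\beta|<\frac{n-1}{2n-1},
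\end{align}
while \eqref{TS} fails for $|\beta|>\frac{n-1}{2n-1}$.
\end{theorem}

For example, let $n=3$ and $1/p-1/r=2/3$. Then $\Gamma$ maps $L^2_tL^p_x$ to $L^2_tL^r_x$ for $10/3<r<30$, and does not for $r<10/3$ or $r>30$. The Foschi-Vilela range is $4<r<12$, and the stationary inequality holds for $3<r<\infty$.

\begin{remark}$ $
\begin{itemize}
\item[(1)] The substance of the theorem is the sufficiency. The necessity comes from elementary examples of the type used in \cite{Fos,Vil,Koh}, for which we claim no novelty.
\item[(2)] We do not decide the cases of equality in \eqref{new}. The proof also gives estimates beyond \eqref{FV} when one time exponent is less than $2$ (see Corollary \ref{corollary_local}), but we do not know the sharp range there.
\end{itemize}
\end{remark}

Our second result is for $H=-\Delta+V$ with $V(x)=v(x/|x|)|x|^{-2}$, where $v\in L^\infty(\mathbb S^{n-1})$ is real-valued. Put $C_{\mathrm H}=(n-2)^2/4$. We assume that $-\Delta_{\mathbb S^{n-1}}+v+C_{\mathrm H}\ge0$ and denote the eigenvalues of this operator by $\nu_j^2$, where $0\le\nu_0\le\nu_1\le\cdots$. We take the Friedrichs extension of $H$ and set
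$$
\Gamma_HF(t)=\int_{-\infty}^te^{-i(t-s)H}F(s)\,ds.
$$
Let $P^\perp$ be the projection onto the orthogonal complement of the radial functions.

\begin{theorem}
\label{theorem_2}
Let $n\ge3$ and $|\beta|<1/2$.\\
{\rm(1)} The subcritical case: Let $\nu_0>0$. Then \eqref{Lorentz} holds for $\Gamma_H$ if
$$
|\beta|<\min\Big\{\nu_0,\frac{n-1}{2n-1}\Big\}.
$$
If $|\beta|\ge\nu_0$ or $|\beta|>\frac{n-1}{2n-1}$, then even \eqref{TS} fails for $\Gamma_H$.\\
{\rm(2)} The critical case: Let $H=-\Delta-C_{\mathrm H}|x|^{-2}$. Then \eqref{Lorentz} holds for $\Gamma_HP^\perp$ if $|\beta|<\frac{n-1}{2n-1}$.
\end{theorem}

Let us describe the idea behind Theorem \ref{theorem_1}. The hardest source is, at each time $s\in[0,1]$, an $L^1$-normalized bump of radius $\Lambda^{-1}\ll1$, whose centre moves in an arbitrary way. At a later time the wave has mass $O(\Lambda^{n-2})$ and amplitude $O(1)$, and \eqref{FV} comes from these two facts alone. We sort the wave packets by the time $\tau$ which they spend near the source. Packets with a given $\tau$ put mass $O(\tau)$ into any unit ball. Our key estimate, Proposition \ref{proposition_heavy}, says that their total mass is $O(\tau^{2-n})$ up to a logarithm, exactly as if the source were at rest. Refined decoupling converts these two bounds into an $L^r$ estimate. Separating heavy tubes from light ones before applying refined decoupling is an idea of Guth-Iosevich-Ou-Wang \cite{GIOW}, from their work on the Falconer problem.

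Section \ref{section_pre} introduces the wave packets and proves a refined Strichartz inequality with no restriction on frequencies. Section \ref{section_local} treats sources and solutions on separated time intervals. The two theorems are proved in Section \ref{section_proof}. Appendix \ref{appendix_A} records the interpolation facts that we use, and Appendix \ref{appendix_B} proves a weighted resolvent estimate.

\section{Preliminaries}
\label{section_pre}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $n$ and the exponents, and $\langle x\rangle=(1+|x|^2)^{1/2}$. Throughout, $I=[0,1]$ and $S=[2,4]\times\R^n$.

\subsection{Wave packets}
Fix $\phi$ with $\hat\phi\in C_0^\infty((-1,1)^n)$ and $\sum_{k\in\Z^n}|\hat\phi(\xi-k)|^2=1$, where $\hat\phi(\xi)=\int e^{-ix\cdot\xi}\phi\,dx$. For $T=(y,k)\in\T:=\Z^n\times\Z^n$ put
$$
\phi_T(x)=e^{ik\cdot x}\phi(x-y),\qquad X_T(t)=y+2tk,\qquad w_T(t,x)=\langle x-X_T(t)\rangle^{-n-1}.
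$$
Fourier series show that $\sum_T|\langle g,\phi_T\rangle|^2=\norm{g}_{L^2}^2$. It follows that $g=\sum_T\langle g,\phi_T\rangle\phi_T$ and $\norm{\sum_Tc_T\phi_T}_{L^2}\le\norm{c}_{\ell^2}$. Also
$$
U(t)\phi_T(x)=e^{i(k\cdot x-t|k|^2)}(U(t)\phi)(x-X_T(t)),
$$
so $|U(t)\phi_T(x)|\le C_N\langle x-X_T(t)\rangle^{-N}$ for $|t|\le4$ and every $N$. We shall use the uniformly local norm
$$
\norm{h}_{\ul}^2=\sup_{x_0\in\R^n}\int|h(x)|^2e^{-|x-x_0|^2}dx.
$$

\begin{lemma}
\label{lemma_packets}
Let $s\in I$, $t\in[2,4]$, $x,x'\in\R^n$ and $h\in L^2$. Then
\begin{align}
\label{bush}
\sum_Tw_T(s,x)w_T(t,x')&\lesssim1,\\
\label{bessel}
\sum_Tw_T(s,x)|\langle h,U(s)\phi_T\rangle|^2&\lesssim\norm{h}_{\ul}^2.
\end{align}
\end{lemma}

\begin{proof}
Summing first in $y$, we bound the left side of \eqref{bush} by $C\sum_k\langle x'-x-2(t-s)k\rangle^{-n-1}$. This is $O(1)$ because $t-s\ge1$.

For $j\in\Z^n$ let $\T_j=\{T\,|\,X_T(s)\in j+[0,1)^n\}$, which contains exactly one $T$ for each $k$. Let $P_j$ be the polynomial $(1+|\cdot-j|^2)^n$. The functions $P_jU(s)\phi_T$, $T\in\T_j$, are bounded in $L^2$ and have Fourier supports in the boundedly overlapping cubes $k+[-1,1]^n$. Hence
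$$
\sum_{T\in\T_j}|\langle h,U(s)\phi_T\rangle|^2\lesssim\norm{h/P_j}_{L^2}^2\lesssim\norm{h}_{\ul}^2.
$$
Since $w_T(s,x)\lesssim\langle x-j\rangle^{-n-1}$ on $\T_j$, summing in $j$ gives \eqref{bessel}.
\end{proof}

\subsection{A refined Strichartz inequality}
For $c\in\ell^2(\T)$ define
$$
u_c(t)=\sum_Tc_TU(t)\phi_T,\qquad E(c)^2=\sup_{(t,x)\in S}\sum_T|c_T|^2w_T(t,x).
$$
Thus $\norm{c}_{\ell^\infty}\le E(c)\le\norm{c}_{\ell^2}$. We need two results from restriction theory. The first is the refined decoupling theorem, which rests on the theorem of Bourgain-Demeter \cite{BD}.

\begin{theorem}[{\cite[Theorem 4.2]{GIOW}}]
\label{theorem_GIOW}
Let $2\le r\le2(n+2)/n$, $\ep>0$, $L\ge2$ and $\mathbb W\subset\T\cap[0,L)^{2n}$. Suppose that for each $(t,x)\in S$ there are at most $M$ elements $T\in\mathbb W$ with $|x-X_T(t)|\le1$. If $c$ is supported in $\mathbb W$ and $1/2\le|c_T|\le1$ there, then
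$$
\norm{u_c}_{L^r(S)}^r\le C_\ep L^\ep M^{r/2-1}\#\mathbb W.
$$
\end{theorem}

To match the notation of \cite{GIOW}, take $R=L^2$. The map $(t,x)\mapsto(t,x/L)$ turns our packets into the usual ones for the paraboloid, on tubes of width $R^{-1/2}$ and length about $1$. There the tubes are thickened by a small power $R^\delta$. This multiplies $M$ by $O(R^{n\delta})$, which is absorbed in $L^\ep$.

The second result is Tao's bilinear estimate, after a dilation and a Galilean transformation.

\begin{theorem}[\cite{Tao}]
\label{theorem_Tao}
Let $\gamma>(n+3)/(n+1)$. If $\hat g_1$ and $\hat g_2$ are supported in cubes whose sides and mutual distance are comparable to $\ell$, then
$$
\norm{U(t)g_1\cdot U(t)g_2}_{L^\gamma(\R^{1+n})}\lesssim\ell^{\,n-(n+2)/\gamma}\norm{g_1}_{L^2}\norm{g_2}_{L^2}.
$$
\end{theorem}

Our sources contain arbitrarily high frequencies, so we cannot afford the factor $L^\ep$. The next proposition trades it for a small loss in the power of $E(c)$.

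\begin{proposition}
\label{proposition_refined}
Let $2<r<2(n+2)/n$ and $0<\theta<1-2/r$. Then, for all $c\in\ell^2(\T)$,
$$
\norm{u_c}_{L^r(S)}\lesssim E(c)^\theta\norm{c}_{\ell^2}^{1-\theta}.
$$
\end{proposition}

\begin{proof}
By Fatou's lemma we may assume that $c\neq0$ has finite support. Put $E=E(c)$ and $A=\norm{c}_{\ell^2}$. Let $L\ge4$ be a power of $2$.

\emph{Step 1.} Suppose that $c_{(y,k)}=0$ unless $k$ lies in a given dyadic cube of side $L$. We claim that, for every $\ep>0$,
\begin{align}
\label{step1}
\norm{u_c}_{L^r(S)}^r\le C_\ep L^\ep E^{r-2}A^2.
\end{align}
By Galilean invariance we may take the cube to be $[0,L)^n$.

Assume first that $y$ is also confined to a dyadic cube of side $L$, which we translate to $[0,L)^n$. For $j\ge0$ let $c^j$ be the part of $c$ where $2^{-j-1}E<|c_T|\le2^{-j}E$. On its support we can take $M\lesssim\min\{4^j,L^n\}$. Theorem \ref{theorem_GIOW} gives
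$$
\norm{u_{c^j}}_{L^r(S)}^r\le C_\ep L^\ep\min\{1,4^{-j}L^n\}^{r/2-1}E^{r-2}A^2.
$$
Summing the norms in $j$ costs a factor $O(\log L)$, and \eqref{step1} follows in this case.

In general write $u_c=\sum_Qu_Q$, according to the dyadic cube $Q$ of side $L$ containing $y$. Let $Q^*$ be the $10\sqrt nL$-neighbourhood of $Q$. These sets overlap boundedly, so $\sum_Qu_Q\one_{Q^*}$ obeys \eqref{step1}. If $y\in Q$ and $x\notin Q^*$, then $|x-X_T(t)|\ge|x-y|/5\ge L$. The rest of $u_c$ is therefore bounded by $CL^{-n}\sum_{y,k}|c_{(y,k)}|\langle x-y\rangle^{-n-1}$. Its norm in $L^r(S)$ is $O(\norm{c}_{\ell^r})$, and $\norm{c}_{\ell^r}^r\le E^{r-2}A^2$. This proves \eqref{step1}.

\emph{Step 2.} For general $c$ we use the Whitney decomposition of Tao-Vargas-Vega \cite{TVV}. For a dyadic cube $\omega$, let $c_\omega$ be the part of $c$ with $k\in\omega$, and let $u_\omega=u_{c_\omega}$. For cubes of equal size, write $\omega\approx\omega'$ if their closures meet. Write $\omega\sim\omega'$ if their closures do not meet but those of their parents do. Then
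\begin{align}
\label{whitney}
u_c^2=\sum_{\substack{\omega\approx\omega'\\ \text{side }L}}u_\omega u_{\omega'}+\sum_{\ell=L,2L,4L,\dots}\ \sum_{\substack{\omega\sim\omega'\\ \text{side }\ell}}u_\omega u_{\omega'}.
\end{align}

The terms of the first sum have spatial Fourier supports in the cubes $\omega+\omega'+[-2,2]^n$, whose doubles overlap boundedly. If $\chi_i$ are smooth cutoffs adapted to these cubes, the map $(h_i)\mapsto\sum\chi_i(D)h_i$ is bounded from $\ell^\gamma L^\gamma$ to $L^\gamma$ for $\gamma=1,2$, hence for $\gamma=r/2$. By \eqref{step1}, the norm of the first sum in $L^{r/2}(S)$ is at most
$$
C\Big(\sum_\omega\norm{u_\omega}_{L^r(S)}^r\Big)^{2/r}\le C_\ep(L^\ep E^{r-2}A^2)^{2/r}.
$$

For the second sum, choose $\gamma$ with $\max\{\frac r2,\frac{n+3}{n+1}\}<\gamma<\frac{n+2}n$. The power of $\ell$ in Theorem \ref{theorem_Tao} is then negative. Conservation of mass gives $\norm{u_\omega u_{\omega'}}_{L^1(S)}\le2\norm{c_\omega}_{\ell^2}\norm{c_{\omega'}}_{\ell^2}$. By H\"older's inequality there is $\sigma=\sigma(n,r)>0$ with
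$$
\norm{u_\omega u_{\omega'}}_{L^{r/2}(S)}\lesssim\ell^{-\sigma}\norm{c_\omega}_{\ell^2}\norm{c_{\omega'}}_{\ell^2},\qquad\omega\sim\omega'.
$$
Each $\omega$ has $O(1)$ partners, so the second sum in \eqref{whitney} has norm $O(L^{-\sigma}A^2)$. Altogether
$$
\norm{u_c}_{L^r(S)}\le C_\ep L^{\ep/r}E^{1-2/r}A^{2/r}+CL^{-\sigma/2}A.
$$
It remains to take $L$ comparable to $(A/E)^{2/\sigma}$ and $\ep$ small.
\end{proof}

\section{Local estimates}
\label{section_local}

The following theorem is the core of the paper.

\begin{theorem}
\label{theorem_local}
Let $n\ge3$, $2<r<2(n+2)/n$ and $\frac{n-1}r-\frac12<\frac n{\tr}<\frac{n-2}2$. Then
$$
\Big\|\int_IU(t-s)F(s)\,ds\Big\|_{L^r(S)}\lesssim\norm{F}_{L^2(I;L^{\tr'})}.
$$
\end{theorem}

We first draw the consequence needed in Section \ref{section_proof}. For intervals $I',J'$ put
$$
\B_{I',J'}(F,G)=\int_{J'}\int_{I'}\langle U(t-s)F(s),G(t)\rangle\,ds\,dt,
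$$
and consider the local estimate
\begin{align}
\label{local}
|\B_{I,J}(F,G)|\lesssim\norm{F}_{L^{\tq'}(I;L^{\tr'})}\norm{G}_{L^{q'}(J;L^{r'})},\qquad J=[2,3]\text{ or }[3,4].
\end{align}
Time reversal and complex conjugation show that both \eqref{IS} and \eqref{local} are symmetric under the exchange of $(q,r)$ and $(\tq,\tr)$. From now on we use the parameters
$$
a=\frac12-\frac1r,\qquad b=\frac12-\frac1{\tr},\qquad\kappa=\frac{n-2}r-\frac n{\tr}=nb-(n-2)a-1.
$$
They satisfy
\begin{align}
\label{identities}
\frac{n-1}r-\frac n{\tr}=\frac12-a+\kappa,\quad\frac n2(b-a)=\frac12-a+\frac\kappa2,\quad\frac n2(a+b)=\frac{1+\kappa}2+(n-1)a.
\end{align}

\begin{corollary}
\label{corollary_local}
Let $0\le a\le b\le1/2$ and $1\le q,\tq\le\infty$. Then \eqref{local} holds in each of the following cases:\\
{\rm(1)} $\kappa\le0$ and $1/\tq\ge\frac n2(b-a)$;\\
{\rm(2)} $0<\kappa<a$, $n\kappa+2a<1$, $1/q>n\kappa/2$ and $1/\tq>\frac12-a+\kappa$.
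\end{corollary}

\begin{proof}
The set of $(a,b,1/q,1/\tq)$ for which \eqref{local} holds is convex by complex interpolation. By H\"older's inequality we may also increase $1/q$ and $1/\tq$. The dispersive estimate gives the points $(d,d,0,0)$, $0\le d\le1/2$. The Keel-Tao estimate
\begin{align}
\label{KT}
\Big\|\int U(-s)F(s)\,ds\Big\|_{L^2}\lesssim\norm{F}_{L^2_tL^{2n/(n+2)}_x}
\end{align}
gives $(0,1/n,0,1/2)$. A convex combination in which this last point has weight $n(b-a)\le1-2a$ proves (1). This part is due to \cite{Fos,Vil}.

For (2) we use the affine coordinates $(a,\kappa,1/q,1/\tq)$. Theorem \ref{theorem_local} and part (1) give, respectively, the points
$$
\Big(\alpha,\kappa',\frac12-\alpha,\frac12\Big),\quad0<\kappa'<\alpha<\frac1{n+2},\qquad\text{and}\qquad\Big(a_0,0,0,\frac12-a_0\Big),\quad0\le a_0\le\frac12.
$$
Take $\kappa_1$ slightly larger than $\kappa$ and $\lambda$ slightly larger than $(n+2)\kappa_1$. Put $\alpha=\kappa_1/\lambda$, $\kappa'=\kappa/\lambda$ and $a_0=(a-\kappa_1)/(1-\lambda)$. The hypotheses $\kappa<a$ and $n\kappa+2a<1$ ensure that $\lambda<1$ and $0<a_0<1/2$. The combination of the two points with weights $\lambda$ and $1-\lambda$ is $(a,\kappa,\frac\lambda2-\kappa_1,\frac12-a+\kappa_1)$. Its last two coordinates are as close as we wish to $n\kappa/2$ and $\frac12-a+\kappa$.
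\end{proof}

We turn to the proof of Theorem \ref{theorem_local}, beginning with normalized sources. Fix $\Lambda\ge1$ and a measurable function $F_s(x)$ on $I\times\R^n$ with
\begin{align}
\label{normalized}
\norm{F_s}_{L^1}\le1,\qquad\norm{F_s}_{L^\infty}\le\Lambda^n\qquad(s\in I).
\end{align}
No constant below depends on $\Lambda$ or $F_s$. For $f\in L^2(I)$ put
$$
g_f=\int_If(s)U(-s)F_s\,ds,\qquad c_T(f)=\langle g_f,\phi_T\rangle.
$$
By \eqref{KT} and \eqref{normalized},
\begin{align}
\label{mass}
\sum_T|c_T(f)|^2=\norm{g_f}_{L^2}^2\lesssim\Lambda^{n-2}\norm{f}_{L^2}^2.
\end{align}
The time which the packet $T$ spends near the source is defined by
$$
\tau_T=\int_Im_T(s)\,ds,\qquad m_T(s)=\int|F_s(x)|w_T(s,x)\,dx.
$$
Both quantities lie in $[0,1]$, and neither depends on $f$.

\begin{lemma}
\label{lemma_density}
For every $\tau>0$ and $(t,x)\in S$,
$$
\sum_{\tau_T\le\tau}|c_T(f)|^2w_T(t,x)\lesssim\tau\norm{f}_{L^2}^2.
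$$
\end{lemma}

\begin{proof}
We have $|c_T(f)|\lesssim\int_I|f|m_T\,ds$, so $|c_T(f)|^2\lesssim\tau_T\int_I|f|^2m_T\,ds$. By \eqref{bush} and \eqref{normalized}, $\sum_Tm_T(s)w_T(t,x)\lesssim1$ for every $s\in I$. The lemma follows.
\end{proof}

\begin{lemma}
\label{lemma_fixed}
Let $s_0\in I$ and $\delta>0$. If $f$ is supported in $\{\delta\le|s-s_0|\le2\delta\}$, then
$$
\norm{U(s_0)g_f}_{\ul}^2\lesssim\delta^{2-n}\norm{f}_{L^2}^2.
$$
\end{lemma}

\begin{proof}
Insert the kernel $(4\pi it)^{-n/2}e^{i|x-y|^2/(4t)}$ of $U(t)$ into $\int|U(s_0)g_f|^2e^{-|x-x_0|^2}dx$, expand the square, and integrate first in $x$. For source times $s$ and $s'$, the modulus of this integral is at most
$$
C\delta^{-n}\sup_{\xi\in\R^n}\Big|\int e^{-(1-i\sigma)|x|^2+i\xi\cdot x}dx\Big|\lesssim\delta^{-n}(1+|\sigma|)^{-n/2},\qquad\sigma=\frac{s-s'}{4(s_0-s)(s_0-s')}.
$$
This does not depend on the source points, and $\norm{F_s}_{L^1}\le1$. Hence
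$$
\norm{U(s_0)g_f}_{\ul}^2\lesssim\delta^{-n}\iint\Big(1+\frac{|s-s'|}{\delta^2}\Big)^{-n/2}|f(s)||f(s')|\,ds\,ds'.
$$
Since $n/2>1$, Young's inequality finishes the proof.
\end{proof}

The next proposition improves \eqref{mass} for the packets with $\tau_T\gg\Lambda^{-1}$. The idea is to measure the mass of these packets at the source itself.

\begin{proposition}[Mass of the heavy packets]
\label{proposition_heavy}
For $0<\tau\le1$,
$$
\sum_{\tau_T\ge\tau}|c_T(f)|^2\lesssim\tau^{2-n}\log^2(2/\tau)\norm{f}_{L^2}^2.
$$
\end{proposition}

\begin{proof}
Let $K$ be the least constant such that $\sum_{\tau_T\ge\tau}|c_T(f)|^2\le K\norm{f}_{L^2}^2$ for all $f\in L^2(I)$. It is finite by \eqref{mass}. Divide $I$ into intervals $I_j$ of equal length $\eta\in[\tau/24,\tau/12]$. Let $f_j$ be the restriction of $f$ to the union of $I_j$ and its neighbours, and let $h_j=f-f_j$. Then $\sum_j\norm{f_j}_{L^2}^2\le3\norm{f}_{L^2}^2$. Since $c_T(f)=c_T(f_j)+c_T(h_j)$ for every $j$, and $m_T\le1$,
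\begin{align}
\label{split}
\tau_T|c_T(f)|^2\le2\eta\sum_j|c_T(f_j)|^2+2\sum_j\int_{I_j}m_T(s_0)|c_T(h_j)|^2ds_0.
\end{align}

We estimate the last term, summed over all $T$. Let $s_0\in I_j$. We have $c_T(h_j)=\langle U(s_0)g_{h_j},U(s_0)\phi_T\rangle$. Integrating \eqref{bessel} against $|F_{s_0}(x)|\,dx$ gives
$$
\sum_Tm_T(s_0)|c_T(h_j)|^2\lesssim\norm{U(s_0)g_{h_j}}_{\ul}^2.
$$
The function $h_j$ vanishes for $|s-s_0|<\eta$. Split it dyadically and apply Lemma \ref{lemma_fixed} to get
$$
\norm{U(s_0)g_{h_j}}_{\ul}\lesssim\sum_\delta\delta^{1-n/2}\Big(\int_{|s-s_0|\le2\delta}|f(s)|^2ds\Big)^{1/2},
$$
where $\delta$ runs over the numbers $\eta,2\eta,4\eta,\dots$ not exceeding $1$. The right side does not involve $j$. As $n\ge3$, its norm in $L^2(ds_0)$ is at most
$$
C\sum_\delta\delta^{(3-n)/2}\norm{f}_{L^2}\lesssim\eta^{(3-n)/2}\log(2/\eta)\norm{f}_{L^2}.
$$

Now sum \eqref{split} over the packets with $\tau_T\ge\tau$, and apply the definition of $K$ to each $f_j$. Taking the supremum over $\norm{f}_{L^2}=1$, we find
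$$
\tau K\le6\eta K+C\eta^{3-n}\log^2(2/\eta).
$$
Since $6\eta\le\tau/2$, the first term on the right can be absorbed, and the claim follows.
\end{proof}

\begin{proposition}
\label{proposition_normalized}
Let $2<r<2(n+2)/n$ and $\gamma>\frac{n-1}r-\frac12$. Then
$$
\norm{U(t)g_f}_{L^r(S)}\lesssim\Lambda^\gamma\norm{f}_{L^2}.
$$
\end{proposition}

\begin{proof}
Assume $\norm{f}_{L^2}=1$. Divide $\T$ into the class $\{\tau_T\le\Lambda^{-1}\}$, for which we set $\tau=\Lambda^{-1}$, and the classes $\{\tau<\tau_T\le2\tau\}$ with $\tau=2^j\Lambda^{-1}<1$, $j\ge0$. Let $c$ be the restriction of $(c_T(f))_T$ to one class. Then
$$
E(c)\lesssim\tau^{1/2},\qquad\norm{c}_{\ell^2}\lesssim\tau^{1-n/2}\log(2\Lambda).
$$
The bound for $E(c)$ is Lemma \ref{lemma_density}. The other bound is \eqref{mass} for the first class and Proposition \ref{proposition_heavy} for the rest. Proposition \ref{proposition_refined} yields
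$$
\norm{u_c}_{L^r(S)}\lesssim\tau^{-\gamma(\theta)}\log(2\Lambda),\qquad\gamma(\theta)=(1-\theta)\frac{n-2}2-\frac\theta2.
$$
As $\theta$ increases to $1-2/r$, $\gamma(\theta)$ decreases to $\frac{n-1}r-\frac12$, which is positive. Choose $\theta$ with $\gamma(\theta)<\gamma$ and sum over the classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_local}]
Put $p=\tr'$, so that $1<p<2n/(n+2)$, and let $f(s)=\norm{F(s)}_{L^p}$. Write $F=\sum_{j\ge0}F^j$, where $F^0$ is the part of $F$ on which $|F|\le f(s)$, and $F^j$ is the part on which $2^{j-1}f(s)<|F|\le2^jf(s)$.

We have $\norm{F^0(s)}_{L^{2n/(n+2)}}\le f(s)$. So the contribution of $F^0$ is controlled by \eqref{KT} and the Strichartz estimate $\norm{U(t)g}_{L^r(S)}\lesssim\norm{g}_{L^2}$.

For $j\ge1$ we have $\norm{F^j(s)}_{L^1}\le2^{(j-1)(1-p)}f(s)$. Define $\Lambda_j$ by $\Lambda_j^n=2^{jp}$. Then $F^j(s)=2\Lambda_j^{-n/\tr}f(s)F_s$, where $F_s$ satisfies \eqref{normalized} with $\Lambda=\Lambda_j$. By Proposition \ref{proposition_normalized}, the contribution of $F^j$ is $O(\Lambda_j^{\gamma-n/\tr}\norm{f}_{L^2})$. By hypothesis we may take $\gamma<n/\tr$, and then the series converges.
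\end{proof}

\section{Proof of Theorems \ref{theorem_1} and \ref{theorem_2}}
\label{section_proof}

The passage from local to global estimates follows the scheme of \cite{KT,Fos}. Up to a null set, $\{s<t\}$ is the disjoint union of the squares $I'\times J'$, where $I'$ lies to the left of $J'$ and they are non-adjacent dyadic intervals of equal length with adjacent parents. Each such square is a translated dilate of one of those in \eqref{local}. If $|I'|=2^j$, then \eqref{local} rescales to
\begin{align}
\label{rescaled}
|\B_{I',J'}(F,G)|\lesssim2^{j\left(\frac1q+\frac1{\tq}-\frac n2(a+b)\right)}\norm{F}_{L^{\tq'}(I';L^{\tr'})}\norm{G}_{L^{q'}(J';L^{r'})}.
\end{align}
For $F,G\in L^1_tL^2_x$ we have $\langle\Gamma F,G\rangle=\sum\B_{I',J'}(F,G)$.

\begin{proof}[Proof of Theorem \ref{theorem_1}]
Assume \eqref{scaling}, \eqref{acc} and \eqref{new}. Then $a,b>0$. By \eqref{identities} and $q,\tq\ge2$,
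$$
\frac12-a+\kappa<\frac1{\tq}\le\frac12,\qquad\frac\kappa2+(n-1)a\le\frac1q\le\frac12.
$$
Since $n\ge3$, it follows that
\begin{align}
\label{consequences}
\kappa<a,\qquad\frac{n\kappa}2<\frac1q,\qquad n\kappa+2a<\kappa+(n+1)a\le\kappa+2(n-1)a\le1.
\end{align}

\emph{The case $1/q+1/\tq<1$.} By symmetry we may assume $a\le b$. Conditions \eqref{scaling} and \eqref{acc} give $1/\tq>\frac n2(b-a)$. Together with \eqref{consequences}, this shows that Corollary \ref{corollary_local} applies, whatever the sign of $\kappa$, with some time exponents $q_1>q$ and $\tq_1>\tq$.

Let $f(s)=\norm{F(s)}_{L^{\tr'}}$ and $g(t)=\norm{G(t)}_{L^{r'}}$. Write $M_\gamma h=(M|h|^\gamma)^{1/\gamma}$, where $M$ is the Hardy-Littlewood maximal operator. Using \eqref{rescaled} with $q_1,\tq_1$ and summing over the squares, we obtain
$$
|\langle\Gamma F,G\rangle|\lesssim\iint\frac{M_{\tq_1'}f(s)\,M_{q_1'}g(t)}{|t-s|^{n(a+b)/2}}\,ds\,dt.
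$$
Here $n(a+b)/2=1/q+1/\tq\in(0,1)$, $\tq_1'<\tq'$ and $q_1'<q'$. The Hardy-Littlewood-Sobolev inequality and the maximal theorem give \eqref{IS}.

\emph{The case $q=\tq=2$.} Now $a=(1+\beta)/n$ and $b=(1-\beta)/n$, and the hypotheses are equivalent to $|\beta|<\frac{n-1}{2n-1}$. The inequalities $\kappa<a$ and $n\kappa+2a<1$ are strict, and so are their analogues with $a$ and $b$ exchanged. By Corollary \ref{corollary_local} and symmetry, \eqref{local} therefore holds with $q=\tq=2$ for all $(a_1,b_1)$ near $(a,b)$.

Let $\B_j$ be the sum of $\B_{I',J'}$ over the squares of side $2^j$. By \eqref{rescaled} and the Cauchy-Schwarz inequality,
$$
|\B_j(F,G)|\lesssim2^{j(1-\frac n2(a_1+b_1))}\norm{F}_{L^2_tL^{\tr_1'}_x}\norm{G}_{L^2_tL^{r_1'}_x},
$$
where $r_1,\tr_1$ correspond to $a_1,b_1$. Fix a small $\eta>0$. At $(a_1,b_1)=(a-\eta,b-\eta)$ the factor is $2^{jn\eta}$. At $(a+2\eta,b-\eta)$ and $(a-\eta,b+2\eta)$ it is $2^{-jn\eta/2}$. Lemma \ref{lemma_bilinear} and \eqref{spaces} now give
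$$
\sum_{j\in\Z}|\B_j(F,G)|\lesssim\norm{F}_{L^2_tL^{\tr',2}_x}\norm{G}_{L^2_tL^{r',2}_x}.
$$
This proves \eqref{Lorentz}. It implies \eqref{TS}, since $p_\beta<2<r_\beta$.

\emph{Necessity.} Suppose that \eqref{IS} holds, so that \eqref{scaling} holds by dilation. By symmetry it suffices to consider the first inequalities in \eqref{acc} and \eqref{new}. Let $c>0$ be a small constant.

Take $F=\one_I(s)\one_{\{|y|\le1\}}$. For large $t$ and $|x|\le ct$, the phase $|x-y|^2/(4(t-s))$ varies by $O(c+1/t)$ on the support of $F$. Hence $|\Gamma F(t,x)|\gtrsim t^{-n/2}$ there, and $\norm{\Gamma F(t)}_{L^r}\gtrsim t^{-n(1/2-1/r)}$. This must belong to $L^q$ at infinity, which is \eqref{acc}.

Next take $F=e^{-i\lambda^2s}\one_{[0,c/\lambda]}(s)\one_{\{|y|\le c/\lambda\}}$ with $\lambda$ large. If $2\le t\le3$ and $||x|-2\lambda t|\le1$, then on the support of $F$,
$$
\frac{|x-y|^2}{4(t-s)}-\lambda^2s=\frac{|x|^2}{4t}+s\Big(\frac{|x|^2}{4t^2}-\lambda^2\Big)+O(\lambda^2s^2+\lambda|y|)=\frac{|x|^2}{4t}+O(c).
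$$
Thus $|\Gamma F(t,x)|\gtrsim\lambda^{-n-1}$ on a shell of volume comparable to $\lambda^{n-1}$. Now \eqref{IS} gives $\lambda^{-n-1+(n-1)/r}\lesssim\lambda^{-1/\tq'-n/\tr'}$. Letting $\lambda\to\infty$, we get $(n-1)/r\le n/\tr+1/\tq$.
\end{proof}

For Theorem \ref{theorem_2} we use the following estimate, proved in Appendix \ref{appendix_B}. Estimates of this form, with a smaller range of $\beta$ when $\nu_0$ is small, were obtained in \cite{MZZ}.

\begin{proposition}
\label{proposition_weighted}
If $\nu_0>0$ and $|\beta|<\min\{\nu_0,1/2\}$, then
$$
\sup_{\operatorname{Im}z>0}\big\||x|^{-1-\beta}(H-z)^{-1}|x|^{-1+\beta}\big\|_{L^2\to L^2}<\infty.
$$
For $H=-\Delta-C_{\mathrm H}|x|^{-2}$ the same holds on the range of $P^\perp$ when $|\beta|<1/2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{theorem_2}]
For the positive statements we use the perturbation argument of \cite{BPST,BM,Miz1}. Let $\nu_0>0$. Then $H\ge\nu_0^2|x|^{-2}$, so the form domain of $H$ is the Sobolev space $W^{1,2}$, and $V$ maps $W^{1,2}$ to $W^{-1,2}$.

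For $\ep>0$ define $\Gamma^\ep$ and $\Gamma_H^\ep$ by inserting the factor $e^{-\ep(t-s)}$ into the integrals. The function $e^{-\ep|t|}$ is an average of the characters $e^{i\lambda t}$. Hence $\Gamma^\ep$ satisfies \eqref{Lorentz} uniformly in $\ep$. The Fourier transform in time turns $\Gamma_H^\ep$ into $-i(H-\lambda-i\ep)^{-1}$. Write $V=YZ$ with $Y=v(x/|x|)|x|^{-1+\beta}$ and $Z=|x|^{-1-\beta}$. The second resolvent identity, applied twice, gives
$$
\Gamma_H^\ep=\Gamma^\ep-i(\Gamma^\ep Y)(Z\Gamma^\ep)-(\Gamma^\ep Y)(Z\Gamma_H^\ep Y)(Z\Gamma^\ep).
$$
By H\"older's inequality in Lorentz spaces, $Z:L^{r_\beta,2}\to L^2$ and $Y:L^2\to L^{p_\beta,2}$ are bounded. By Proposition \ref{proposition_weighted} and Plancherel's theorem, $Z\Gamma_H^\ep Y$ is bounded on $L^2_tL^2_x$ uniformly in $\ep$. These bounds may be composed. Indeed, each function to which $Y$ is applied has the form $Zh$ with $h\in L^2_tW^{1,2}_x$, and the restrictions of $Vh$ to expanding annuli converge to $Vh$ in $L^2_tW^{-1,2}_x$ by Hardy's inequality. So $\Gamma_H^\ep$ satisfies \eqref{Lorentz} uniformly in $\ep$, and we let $\ep\to0$.

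In the critical case, $P^\perp$ is bounded on Lorentz spaces and commutes with all the operators above. On its range $H\ge(n-1)|x|^{-2}$. The same argument proves (2).

Suppose now that \eqref{TS} holds for $\Gamma_H$. Then it holds with the same constant for $H_y=-\Delta+V(\cdot+y)$. As $|y|\to\infty$, $H_y\varphi\to-\Delta\varphi$ for $\varphi\in C_0^\infty$, so $e^{-itH_y}\to U(t)$ strongly. By Fatou's lemma \eqref{TS} holds for $\Gamma$, and Theorem \ref{theorem_1} gives $|\beta|\le\frac{n-1}{2n-1}$.

Finally let $\psi_0$ be a ground state of $-\Delta_{\mathbb S^{n-1}}+v$, and consider the solution
$$
u(t,x)=(1+4it)^{-\nu_0-1}|x|^{\nu_0-\frac{n-2}2}e^{-|x|^2/(1+4it)}\psi_0(x/|x|)
$$
of $i\partial_tu=Hu$. The source $F=\one_I(s)u(s)$ belongs to $L^2_tL^{p_\beta}_x$, and $\Gamma_HF(t)=u(t)$ for $t>1$. Since $u(t)\in L^{r_\beta}$ only if $\beta<\nu_0$, this inequality is necessary. By duality so is $-\beta<\nu_0$.
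\end{proof}

\appendix

\section{Real interpolation}
\label{appendix_A}

We use two standard facts, in the same way as \cite[Section 6]{KT}. The first is a special case of \cite[Section 3.13, Exercise 5(b)]{BL}.

\begin{lemma}
\label{lemma_bilinear}
Let $(A_0,A_1)$, $(B_0,B_1)$ and $(C_0,C_1)$ be Banach couples. A bilinear map which is bounded from $A_0\times B_0$ to $C_0$, and from $A_0\times B_1$ and $A_1\times B_0$ to $C_1$, is bounded from $(A_0,A_1)_{1/3,2}\times(B_0,B_1)_{1/3,2}$ to $(C_0,C_1)_{2/3,1}$.
\end{lemma}

The second identifies the spaces. Let $\ell^p_\sigma$ have the norm $\norm{(2^{j\sigma}c_j)_{j\in\Z}}_{\ell^p}$. For $0<\theta<1$, $p_0\ne p_1$ and $\sigma_0\ne\sigma_1$,
\begin{align}
\label{spaces}
(L^2_tL^{p_0}_x,L^2_tL^{p_1}_x)_{\theta,2}=L^2_tL^{p,2}_x,\qquad(\ell^\infty_{\sigma_0},\ell^\infty_{\sigma_1})_{\theta,1}=\ell^1_\sigma,
\end{align}
where $1/p=(1-\theta)/p_0+\theta/p_1$ and $\sigma=(1-\theta)\sigma_0+\theta\sigma_1$.

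\section{Proof of Proposition \ref{proposition_weighted}}
\label{appendix_B}

By separation of variables, $H$ is the orthogonal sum of the Friedrichs operators $h_\nu=-\partial_\rho^2+(\nu^2-\frac14)\rho^{-2}$ on $L^2(\R_+,d\rho)$ with $\nu=\nu_j$. In the critical case only values $\nu\ge\sqrt{n-1}$ occur on the range of $P^\perp$. So in both cases $\nu\ge\nu_*$ for some $\nu_*>|\beta|$. Fix $\mu$ with $|\beta|<\mu<\min\{\nu_*,1/2\}$. We show that the kernel of $(h_\nu-z)^{-1}$ satisfies
\begin{align}
\label{kernel}
|G_\nu(\rho,\rho')|\lesssim\sqrt{\rho\rho'}\,B^{-\mu},\qquad B=\frac12\Big(\frac\rho{\rho'}+\frac{\rho'}\rho\Big),
\end{align}
uniformly in $\nu\ge\nu_*$ and $\operatorname{Im}z>0$. The weighted kernel is then at most $C(\rho\rho')^{-1/2}(\rho'/\rho)^\beta B^{-\mu}$. In the variable $\log\rho$ this is a convolution with an integrable function, and the proposition follows.

By Weber's formula (see \cite{FFFP}), the kernel of $e^{-ith_\nu}$ for $t>0$ is
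$$
e^{-i\pi\nu/2}\frac{\sqrt{\rho\rho'}}{2it}\,e^{i(\rho^2+\rho'^2)/(4t)}J_\nu\Big(\frac{\rho\rho'}{2t}\Big).
$$
Insert this into $(h_\nu-z)^{-1}=i\int_0^\infty e^{izt}e^{-ith_\nu}dt$ and put $x=\rho\rho'/(2t)$. We get
\begin{align}
\label{integral}
|G_\nu(\rho,\rho')|=\frac{\sqrt{\rho\rho'}}2\Big|\int_0^\infty e^{i(Bx+\zeta/x)}J_\nu(x)\frac{dx}x\Big|,\qquad\zeta=\frac{z\rho\rho'}2.
\end{align}
Uniformly in $\nu\ge\nu_*$ we have $|J_\nu(x)|+|xJ_\nu'(x)|\lesssim x^{\nu_*}$ for $x\le1$, by the power series, and $|J_\nu(x)|\lesssim x^{-1/3}$ by \cite{Lan}. This proves \eqref{kernel} when $B\le2$.

Let $B\ge2$ and $X>0$. For $B/2\le B_1\le2B$ and any function $A$ on $[X,2X]$ we claim that
\begin{align}
\label{vdc}
\Big|\int_X^{2X}e^{i(B_1x+\zeta/x)}A(x)\frac{dx}x\Big|\lesssim\min\{1,(BX)^{-1/2}\}\,\big(\sup|A|+\operatorname{Var}A\big).
\end{align}
The factor $e^{-\operatorname{Im}\zeta/x}$ is monotone and at most $1$, so we may assume that $\zeta$ is real. If $|\zeta|\le B_1X^2/2$, the derivative of the phase is monotone and at least $B_1/2$. Otherwise its second derivative has modulus $\gtrsim B/X$. In either case \eqref{vdc} follows from van der Corput's lemma and the trivial bound.

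Split the integral in \eqref{integral} into the pieces $[X,2X]$, $X\in2^{\Z}$. For $X\le1/2$, \eqref{vdc} with $A=J_\nu$ bounds the piece by $CX^{\nu_*}(BX)^{-\mu}$. For $X\ge1$ we use Schl\"afli's formula
$$
J_\nu(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(x\sin\varphi-\nu\varphi)}d\varphi-\frac{\sin\nu\pi}\pi\int_0^\infty e^{-x\sinh t-\nu t}dt.
$$
To the first term we apply \eqref{vdc} with $B_1=B+\sin\varphi$ and $A=1$. The last integral is monotone in $x$ and at most $1/\nu_*$, so it can serve as $A$. Thus the piece is $O((BX)^{-1/2})$. Summing in $X$ gives \eqref{kernel}.\qed

\end{document}
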